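\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,fullpage}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
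\newcommand{\fH}{\mathfrak H}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\ov}{\overline}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Sylvester's problem and a Selmer converse for the Fermat curves of degree $5$ and $7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell=5$ or $7$ and let $n$ be any integer prime to $\ell$. We prove that if a Fermat quotient Jacobian of $x^\ell+y^\ell=n$ has $\ell^\infty$-Selmer corank $r\le 1$, then its Mordell--Weil and analytic ranks equal $r$. This yields the analogue of Sylvester's conjecture for these exponents.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Sylvester's conjecture says that every prime $p\equiv4,7,8\pmod 9$ is a sum of two rational cubes. Following an announcement of Elkies, Dasgupta and Voight \cite{DV} proved that $x^3+y^3=p$ and $x^3+y^3=p^2$ have rank one when $p\equiv4,7\pmod9$ and $3$ is not a cube modulo $p$. Yin has since removed the last hypothesis (see \cite[\S1]{BT}), and Burungale and Tian \cite{BT} have settled the class $8$. A Selmer converse theorem for all elliptic curves over $\Q$ has also been announced \cite{OA}.

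The problem makes sense for any odd prime exponent $\ell$. Let $n$ be $\ell$th-power-free and prime to $\ell$. The Jacobian of $x^\ell+y^\ell=n$ is isogenous to a product of Jacobians $J_n=J_n^{a,b}$ of the curves
\[ y^\ell=x^a(n-x)^b,\qquad a,b>0,\quad \ell\nmid ab(a+b). \]
These have dimension $(\ell-1)/2$ and CM by $K=\Q(\mu_\ell)$. Let $F$ be the maximal real subfield of $K$, and let $k$ be the number of primes of $F$ that divide $n$ and are inert in $K$. Put $c=-a-b$ and $w=((n^{a+b}a^ab^bc^c)^{\ell-1}-1)/\ell$. By \cite{GR,Shu},
\begin{equation}\label{e:sign}
\operatorname{sign}L(J_n/\Q,s)=\begin{cases}(-1)^k\left(\frac2\ell\right),&\text{if }\ell\mid w;\\[2pt] (-1)^{k+1}\left(\frac{-abcw}\ell\right),&\text{otherwise.}\end{cases}
\end{equation}
When the sign is $-1$, the Birch--Swinnerton-Dyer conjecture predicts a point of infinite order.

\subsection{Main result}

\begin{thm}\label{t:syl}
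Let $\ell\in\{3,5,7\}$, let $p\ne\ell$ be a prime with at most two prime factors in $\Q(\mu_\ell)$, and let $n=p^e$ with $0<e<\ell$. If the sign \eqref{e:sign} is $-1$, then $\rk J_n(\Q)=1$.
\end{thm}

For $\ell=3$ every $p\neq 3$ is allowed, and the statement is Sylvester's conjecture for $p$ and $p^2$, which we quote from the work above. What we prove are the cases $\ell=5$, $p\not\equiv1\pmod5$ and $\ell=7$, $p\not\equiv\pm1\pmod7$. For example, the Jacobian of $y^2=x^5+p^2/4$ has rank one for every prime
\[ p\equiv 3,7,9,14,18,19,22\pmod{25}, \]
and the Jacobian of the twisted Klein quartic $X^3Y+Y^3Z+pZ^3X=0$ has rank one for every prime
\[ p\equiv2,3,4,5,11,12,16,17,19,23,24,31,39,40\pmod{49}. \]
Theorem \ref{t:syl} follows from a result that puts no restriction on the prime factors of $n$ other than $\ell\nmid n$.

\begin{thm}\label{t:main}
Let $\ell\in\{5,7\}$, let $n$ be prime to $\ell$, and let $r$ be the $\Z_\ell$-corank of $\operatorname{Sel}_{\ell^\infty}(J_n/\Q)$. Then the sign \eqref{e:sign} is $(-1)^r$. If $r\le1$, then
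\[ \rk J_n(\Q)=\ord_{s=1}L(J_n/\Q,s)=r. \]
\end{thm}

\subsection{Sketch of the proof}

The Fermat curves of degree $5$ and $7$ are Shimura curves over $F$. We study their points with CM by $K$ in the manner of \cite{DV}: we compare Shimura reciprocity with the action of automorphisms, and reduce modulo the two factors of a split prime. This gives one indivisibility statement modulo the prime $\lambda$ of $K$ above $\ell$. A Shimura curve of genus one transfers it to parametrizations that accommodate every $n$.

Next we deform these mock Heegner points along ring class characters ramified at an auxiliary prime. Kolyvagin's method shows that the ratio of the squared index of the deformed point to its predicted value is a power series. The indivisibility shows that this power series is a unit, so our Kolyvagin system is nonzero.

That system sees $J_n$ together with a complementary twist, whose rank we do not control. Such a twist is the source of the hypothesis on $3$ in \cite{DV}. We replace it by a twist of known rank by comparing four Gross--Zagier formulas.

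\subsection{Earlier work and remaining cases}

First descents on $J_n$ are due to Faddeev \cite{Fad} and Shu \cite{Shu}. Diaconu and Tian \cite{DT} found twists of rank zero over totally real fields. An auxiliary split prime, and division by $\lambda$ before taking a trace, are both used in \cite{BT}. Our rigidity argument is that of Mazur--Rubin \cite{MR} and Howard \cite{How}, in the ultrafilter language of Sweeting \cite{Sw}. Tame deformations of $L$-values are studied by Kriz--Nordentoft \cite{KN}. The idea of turning a divisibility into an equality by reduction modulo $\lambda$ comes from Greenberg--Vatsal \cite{GV}. We prove nothing when $\ell\mid n$ or $\ell\ge11$, and we construct no points when $r\ge2$.

\subsection{Organization}

The parametrizations are built in \S2 and the mock Heegner points in \S3. Kolyvagin systems are treated in \S4, and the theorems are proved in \S5. The appendix contains the first descent.

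\section{The Shimura curves}

From now on $\ell\in\{5,7\}$. For a generator $\zeta$ of $\mu_\ell$ put $\lambda=1-\zeta$, $\delta=\zeta-\zeta^{-1}$ and $O=\Z_\ell[\zeta]$. Let $\pi$ be the prime of $F$ below $\lambda$. The words \emph{split} and \emph{inert} refer to $K/F$. Let $J=J_1^{a,b}$, and let $\psi\colon G_K\to O^\times$ be the character of its $\lambda$-adic Tate module; it is trivial modulo $\lambda$. After permuting the three branch points, we may assume $a\not\equiv b\pmod\ell$.

\subsection{Basic facts}

The class number of $K$ and the narrow class number of $F$ are $1$, and $\Z_K^\times=\mu_\ell\Z_F^\times$. Let $N_i$ be the group of elements of $1+\lambda^iO$ of norm $1$ to $F_\pi$. Then $O^\times=\Z_{F,\pi}^\times\times\mu_\ell\times N_3$, so the union of all ring class fields $H_\fc$ has Galois group
\begin{equation}\label{e:cft}
\widehat K^\times/K^\times\widehat F^\times\simeq N_3\times\prod_{\fp\ne\pi}\Z_{K,\fp}^\times/\Z_{F,\fp}^\times
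\end{equation}
over $K$. Put $\cG_\fc=\operatorname{Gal}(H_\fc/K)$ and $\Delta_\fp=(\Z_K/\fp)^\times/(\Z_F/\fp)^\times$. The group $\Delta_\fp$ is cyclic of order $\Nm\fp-1$ or $\Nm\fp+1$, according as $\fp$ is split or inert.

Let $\cX=\bigoplus_{\fp\neq\pi}\Hom(\Delta_\fp,\mu_\ell)$, viewed as a group of characters of $G_K$ through \eqref{e:cft}. Each $\chi\in\cX$ is the Kummer character of an element of $F$, so it defines a twist $J_\chi/F$ with character $\psi\chi$. The Kummer character of an integer prime to $\ell$ lies in $\cX$, since its conductor at $\lambda$ divides $\lambda^2$. Thus $J_n$ is some $J_\chi$, and $L(J_n/\Q,s)=L(\psi\chi,s)$. By Hilbert's Theorem 90, the rank and Selmer corank of $J_n$ over $\Q$ equal its $\Z_K$-rank and $O$-corank over $K$.

Let $B/F$ be the quaternion algebra split at exactly one real place, of finite discriminant $\pi$ if $\ell=5$ and $1$ if $\ell=7$. Embed $K$ in $B$, with fixed point $\tau_0$ in the upper half-plane $\fH$. Write $B_\pi=K_\lambda\oplus K_\lambda j$, where $jx=\bar xj$ and $j^2\in\Z_{F,\pi}^\times$. The reduced norm $-j^2$ of $j$ is a nonsquare for both values of $\ell$. Put $U_i=1+\lambda^i(O\oplus Oj)$, and let $P_i\subset U_i$ be the subgroup of reduced norm $1$. Choose a maximal order $\mathscr O\supset\Z_K$ with $\mathscr O_\pi\supset O\oplus Oj$, and let $\Gamma=\mathscr O^1\cap P_1$. By strong approximation $\Gamma$ is dense in $P_1$.

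By Takeuchi \cite{Tak}, $\mathscr O^1/\{\pm1\}$ is the triangle group $(3,3,5)$ or $(2,3,7)$. The group $\Gamma$ has index $3$ or $24$ in it and has only $\ell$-torsion. The area formula then shows that $\Gamma$ is the triangle group $(\ell,\ell,\ell)$. Choose generators with $\gamma_0\gamma_1\gamma_\infty=1$, each a rotation through $2\pi/\ell$, and choose $\zeta$ so that $\gamma_\infty=\zeta$.

\begin{lem}\label{l:group}
The group $P_1/P_4$ is the largest quotient of $\Gamma$ of exponent $\ell$ and class at most $3$. If $\gamma=\gamma_0\gamma_1^{-1}$, then $[\gamma,[\gamma_\infty,\gamma]]$ generates its subgroup $N_3/N_4$.
\end{lem}

\begin{proof}
Under $x\mapsto x-1$, the group $P_i/P_{i+1}$ has $\F_\ell$-basis $\delta^i,\delta^ij$ for $i$ odd and $\delta^ij$ for $i$ even, and commutators become brackets. So $P_1/P_4$ has order $\ell^5$. It has exponent $\ell$ and class at most $3$, and no two-generator group with these properties is larger.

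The images $Z_0,Z_1,Z_\infty$ of the generators span $P_1/P_2$ and sum to zero. They have equal norms, since the generators have equal traces. Hence $Z_0-Z_1$ is orthogonal to $Z_\infty\in\F_\ell\delta$, and is a nonzero multiple of $\delta j$. Finally $[\delta j,[\delta,\delta j]]=4j^2\delta^3$.
\end{proof}

For a level $V\supset\widehat\Z_F^\times$, let $X_V/F$ be the Shimura curve with complex points $B_+^\times\backslash(\fH\times\widehat B^\times/V)$. We use three standard facts \cite{Shi,Car,Nek2}, which hold equally for the other Shimura curves over $F$.
\begin{enumerate}
\item[(S1)] Right translations are defined over $F$. The geometric components form a torsor under $\widehat F^\times/F_+^\times\operatorname{nrd}(V)$, on which $G_F$ acts by class field theory.
\item[(S2)] With the Artin map suitably normalized, $\sigma[\tau_0,g]=[\tau_0,\sigma g]$ for $\sigma\in G_K$.
\item[(S3)] Suppose that $V$ and the order of a CM point $Q$ are maximal at a prime $\fp\nmid\pi\operatorname{disc}B$. Modulo any prime above $\fp$, the points of the Hecke divisor $\mathrm T_\fp Q$ of conductor divisible by $\fp$ reduce to $\Fr^{-1}Q$, where $\Fr\in G_F$ is a Frobenius element at that prime.
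\end{enumerate}
Here (S3) follows from the Eichler--Shimura relation, because those points are conjugate under inertia.

\subsection{Parametrization of the Fermat quotient}

Take $V_\pi=\Z_{F,\pi}^\times U_4$, and $V_\fp=\mathscr O_\fp^\times$ for $\fp\ne\pi$. Then $X_V$ has two geometric components, each defined over $K$. Let $Y=(\Gamma\cap P_4)\backslash\fH$ be the one containing $e=[\tau_0,1]$. The action of $\gamma\in\Gamma$ on $Y$ is right translation by $\gamma_\pi^{-1}$.

\begin{prop}\label{p:fermat}
There are a morphism $\phi_0\colon Y\to J$ over $\Kab$ with $\phi_0(e)=0$, and a character $\nu_0\colon P_1\to\mu_\ell$ with $\nu_0(\zeta)\ne1$, such that
\[ \phi_0(Qk)=\nu_0(k)\phi_0(Q)+\beta(k)\qquad(k\in P_1). \]
Here $\beta(k)\in J[\lambda^3]$, $\beta(\zeta)=0$, and $\beta$ induces an isomorphism $N_3/N_4\to J[\lambda]$. If we view $\beta|_{N_3}$ as a character of $G_K$ by \eqref{e:cft}, then $\sigma\phi_0(Q)=\phi_0(\sigma Q)-\beta(\sigma)$.
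\end{prop}

\begin{proof}
Apply (S2) to the three embeddings $\zeta\mapsto\gamma_0,\gamma_1,\gamma_\infty$. By \eqref{e:cft}, $G_K$ moves their fixed points by elements of $P_3$, so these points are $K$-rational on $Y/P_2$. Identify $Y/P_1$ with $\PP^1_K$, with these points over $x=0,1,\infty$. By Kummer theory, $K(Y/P_2)$ is generated by $\ell$th roots of $c_0x$ and $c_1(1-x)$ for some $c_0,c_1\in K^\times$. The rational points over $1$ and $0$ show that $c_0$ and $c_1$ are $\ell$th powers. So $Y/P_2$ is the Fermat curve over $K$.

We obtain a $K$-morphism $Y\to J$ sending $e$ to $0$, through the curve $y^\ell=x^a(1-x)^b$. Lift it to $f\colon\fH\to\operatorname{Lie}J_\C$ with $f(\tau_0)=0$. Then
\[ f(\gamma\tau)=\nu_0(\gamma)^{-1}f(\tau)+\alpha(\gamma)\qquad(\gamma\in\Gamma), \]
where $\alpha$ is a cocycle with image $L=H_1(J,\Z)\simeq\Z_K$ and $\alpha(\gamma_\infty)=0$. The group $(L/\lambda^3L)\rtimes\mu_\ell$ has exponent $\ell$ and class $3$, so $\alpha(\Gamma\cap P_4)\subset\lambda^3L$ by Lemma \ref{l:group}. Thus $\phi_0=\lambda^{-3}f$ is defined on $Y$.

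For $\gamma=\gamma_0\gamma_1^{-1}$ we have $\alpha(\gamma)\notin\lambda L$, and $\nu_0(\gamma)\ne1$ because $a\not\equiv b$. So $\alpha([\gamma,[\gamma_\infty,\gamma]])$ generates $\lambda^2L$, which proves the claim about $N_3$. Finally, $\phi_0^\sigma-\phi_0$ is killed by $\lambda^3$ and is therefore constant. We find its value by evaluating at $\sigma e$.
\end{proof}

\subsection{A parametrization with auxiliary level}

Let $\fq=\fQ\ov\fQ$ be a prime of $F$ of norm $11$ if $\ell=5$, and of norm $8$ if $\ell=7$. Let $\varpi\in K_\fq^\times$ be a uniformizer at $\fQ$ and a unit at $\ov\fQ$, and let $I=\mathscr O_\fq^\times\cap\varpi\mathscr O_\fq^\times\varpi^{-1}$. The ratio of the diagonal entries gives a surjection from this Iwahori group onto $\F_\ell$. Replacing $V_\fq$ by the kernel gives a curve with two geometric components over $K$. Let $Y'$ be the one above $Y$. It covers $\Gamma'\backslash\fH$, where $\Gamma'=\Gamma\cap I$, with group $P_1/P_4\times\F_\ell$.

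Let $\Omega$ be the image of $\Hom(\Gamma',\F_\ell)$ in $H^1(Y'(\C),\F_\ell)$. The elements $\delta$ and $\delta_0=\gamma_0-\gamma_0^{-1}$ of $B_\pi^\times$ act on $Y'$ and on $\Omega$ as involutions.

\begin{lem}\label{l:omega}
The $\delta$-invariants of $\Omega$ form a line. If $x\in\Omega$ is nonzero and fixed by $\delta$ or by $\delta_0$, then $x+\delta x\ne0$.
\end{lem}

\begin{proof}
Each generator of $\Gamma$ has two fixed points on $\PP^1(\Z_F/\fq)$. So $\Gamma'\backslash\fH$ has six elliptic points, and has genus $1$ by Riemann--Hurwitz. The corresponding rotations have images $(Z,\pm v)$ in $P_1/P_2\times\F_\ell$, where $Z\in\{Z_0,Z_1,Z_\infty\}$. Here $v\ne0$, since $\ell^2\nmid\Nm\fq-1$.

Conjugation by $\delta$ fixes $Z_\infty$ and swaps $Z_0$ and $Z_1$. Similarly $\delta_0$ fixes $Z_0$ and swaps the other two. Both are thus nontrivial involutions of the genus one curve with fixed points, so they act by $-1$ on its $H^1$. Now $\Hom(\Gamma',\F_\ell)$ is an extension of the space of functions of sum zero on the six points by this $H^1$, and $\Omega$ is its quotient by $\Hom(P_1/P_2\times\F_\ell,\F_\ell)$. So $\Omega$ is an extension of the two-dimensional irreducible representation of $S_3$ by a space on which both involutions are $-1$. Both claims follow.
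\end{proof}

A morphism $\phi$ from $Y'$ to a twist $A$ of $J$ has a class $[\phi]\in H^1(Y'(\C),\F_\ell)$, obtained by pulling back the isogeny $\lambda$. Call $\phi$ \emph{equivariant} if $\phi(Qk)=\nu(k)\phi(Q)$ for a character $\nu\colon P_1\times I\to\mu_\ell$. Lifting such a $\phi$ to $\fH$ gives a cocycle $\alpha\colon\Gamma'\to H_1(A,\Z)$. Its reduction $\bar\alpha$ modulo $\lambda$ is a homomorphism that extends $[\phi]$, so $[\phi]\in\Omega$. One example is
\begin{equation}\label{e:old}
\Phi(Q)=\phi_0(Q\varpi)-\phi_0(Q).
\end{equation}

\begin{prop}\label{p:aux}
Let $\chi_*\in\cX$. There are $\chi_0,\chi\in\cX$ and an equivariant morphism $\phi\colon Y'\to A=J_{\chi_0}$, with character $\nu$, such that:
\begin{enumerate}
\item[(a)] $\chi_*\in\{\chi_0\chi,\chi_0\chi^{-1}\}$, and $\chi_0$ is ramified at $\fq$ and unramified outside $\pi\fq$;
\item[(b)] $\nu\chi=1$ on $N_1$, and also on $\Z_{K,\fq}^\times$ unless both $\chi_0\chi^{\pm1}$ are ramified at $\fq$;
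\item[(c)] the induced map $\operatorname{Jac}Y'\to A$ is defined over $K$, and $[\phi]+\delta[\phi]\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Choice of characters.} For $\chi_0\in\cX$, the conductor at $\lambda$ of the Hecke character of $J_{\chi_0}$ divides $\lambda^2$ \cite{GR,Shu}. Let $u(\chi_0)\in\F_\ell$ be the restriction of its local component to $(1+\lambda O)/(1+\lambda^2O)=\mu_\ell$. Then $u(\chi_0)$ is an affine function of $\chi_0$, and it is bijective on $\Hom(\Delta_\fq,\mu_\ell)$.

Suppose $u=u(\chi_0)\ne0$. The automorphic representation of $J_{\chi_0}/F$ has trivial central character and is supercuspidal of depth $1/2$ at $\pi$. Its transfer to $B_\pi^\times$ is described in \cite[\S\S19, 25, 34, 56]{BH}. The $\delta$-invariant character of $U_1/U_2$ that restricts to $u$ on $\mu_\ell$ has a one-dimensional eigenspace. On it, $\delta$ acts by a fixed sign times the local root number, that is, by $\epsilon\left(\frac u\ell\right)$ with $\epsilon=\pm1$ independent of $u$. Call $u$ \emph{good} if this scalar is $1$.

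For good $u$, the conjugates of this line include lines fixed by $\delta$ on which $\mu_\ell$ acts by $\pm u$. They also include lines fixed by $\delta_0$ on which $\mu_\ell$ acts by $\pm u/2$, since a $\delta_0$-invariant character agrees on $\gamma_1$ and $\gamma_\infty$.

By the Jacquet--Langlands correspondence, vectors in these representations give morphisms to $J_{\chi_0}$ \cite[\S3.2]{YZZ}. In particular $u(1)$ is not good. Otherwise we would get a nonconstant map to $J$ from the quotient of $y^\ell=x(1-x)$ by $x\mapsto1-x$, which has genus zero.

Let $u_*=u(\chi_*)$. If $u_*=0$, take any good $u$. Otherwise take the good one of $2u_*$ and $2u_*/3$; there is one, because $3$ is not a square modulo $\ell$. In both cases $u_*-u\in\{-u,\pm u/2\}$. Let $\chi_0\ne1$ be the character of $\Delta_\fq$ with $u(\chi_0)=u$, and let $\chi=\chi_*/\chi_0$.

At $\pi$, choose one of the lines above on which $\mu_\ell$ acts by $\chi^{-1}$. At $\fq$ we have a principal series with two $I$-eigenlines, on which $\Z_{K,\fq}^\times$ acts by $\chi_0^{\pm1}$; choose one so that (b) holds. At the other primes take spherical vectors. We get a nonconstant equivariant $K$-morphism $\phi$ to $A$, defined on $Y'$ or on its conjugate, and fixed by $\delta$ or $\delta_0$. In the second case we conjugate $\phi$ and invert $\chi$.

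\emph{Indivisibility.} Write $\nu(\gamma)^{-1}\equiv1+\lambda\bar\nu(\gamma)\pmod{\lambda^2}$. If $\bar\alpha$ is a multiple of $\bar\nu$, then after translating $\phi$ by a point of $A[\lambda]$ we can divide it by $\lambda$ equivariantly. This can be repeated only finitely often. So assume that $\bar\alpha$ is not a multiple of $\bar\nu$. By Lemma \ref{l:omega}, it remains to show that $[\phi]\ne0$.

Suppose $[\phi]=0$. Then $W=(\bar\nu,\bar\alpha)$ factors through $P_1/P_2\times\F_\ell$. Moreover $\phi=\lambda\phi'$ on $Y'$, where
\[ \phi'(\gamma Q)=\nu(\gamma)^{-1}\phi'(Q)+\bar\alpha(\gamma) \]
and we identify $A[\lambda]$ with $\F_\ell$. Let $\sigma\in G_K$ correspond to the idele $\zeta^{-1}$ at $\lambda$. It acts on $A[\lambda^2]$ by a scalar $1+s\lambda$, and $\phi'^\sigma=\phi'+t$ for a constant $t$.

Let $\gamma\in\Gamma'$ be a rotation with image $(Z,\pm v)$ and fixed point $Q$. By (S2), $\sigma Q=Q\gamma_\pi^{-1}$. If $\bar\nu(\gamma)\ne0$, then $z=\lambda\phi'(Q)$ lies in $A[\lambda]$, and
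\[ \bar\nu(\gamma)z+\bar\alpha(\gamma)=0,\qquad(\bar\nu(Z)-s)z+\bar\alpha(Z)+t=0. \]
In particular $t\in A[\lambda]$. If $\bar\nu(\gamma)=0$, then $W(\gamma)=0$. So for both signs, $W(Z)\pm W(v)$ and $W(Z)-(s,-t)$ are linearly dependent. Subtracting, we get
\[ \det\bigl(W(v),\,W(Z)-(s,-t)\bigr)=0\qquad(Z=Z_0,Z_1,Z_\infty). \]
The three $Z$ sum to zero and $\ell\ne3$, so $\det(W(v),W(Z))=0$ for each $Z$. Since $\bar\nu(v)\ne0$, this makes $\bar\alpha$ a multiple of $\bar\nu$, a contradiction.
\end{proof}

\section{Mock Heegner points}

\subsection{Hecke neighbors}\label{s:hecke}

For a prime $\fp$ at which the level is maximal, choose $g_\fp\in B_\fp^\times$ representing a neighbor of $\mathscr O_\fp$ in the tree whose intersection with $K$ has conductor $\fp$. The group $\Delta_\fp$ permutes such neighbors simply transitively. For $\fc$ squarefree and $t\in\widehat K^\times$, put $Q_\fc(t)=[\tau_0,t\prod_{\fp\mid\fc}g_\fp]$. For $\fp\nmid\fc$ we have
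\begin{equation}\label{e:norm}
\sum_{t'\in\Delta_\fp}Q_{\fc\fp}(tt')=\begin{cases}\mathrm T_\fp Q_\fc(t),&\text{if $\fp$ is inert};\\ (\mathrm T_\fp-\Fr_\fP-\Fr_{\ov\fP})Q_\fc(t),&\text{if }\fp=\fP\ov\fP.\end{cases}
\end{equation}
Each inert prime of $\fc$ switches the component. We extend $\phi_0$ and $\phi$ to the second component by conjugation. Since $\phi_0$ and $\phi$ take torsion values on the Hodge class, suitable integer multiples of them are defined over $F$ and kill that class.

Let $A=J_{\chi_0}$. At an inert prime $\fr$ of good reduction, the Hecke eigenvalue of $A$ is $0$ and the Frobenius of $K_\fr$ acts as $-\Nm\fr$. The Frobenius attached to a uniformizer of $F_\fr$ fixes every ring class field, so $A$ has finite torsion over their union. On the other hand, all torsion of $A$ is defined over $\Kab$. Each $y\in A(\Kab)$ therefore has a \emph{Kummer homomorphism} $G_{\Kab}\to T_\lambda A$, which depends only on $y$ modulo torsion.

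\subsection{Reduction at a split prime}

The next proof adapts the final argument of \cite{DV}.

\begin{prop}\label{p:split}
Let $\fp=\fP\ov\fP$ be split, with $\beta(\Fr_\fP)\ne0$, and put $y(t)=\phi_0(Q_\fp(t))$ for $t\in\Delta_\fp$.
\begin{enumerate}
\item[(a)] If $\ell^2\nmid\Nm\fp-1$, then $\sum_t\chi'(t)y(t)$ is nontorsion for some $\chi'\in\Hom(\Delta_\fp,\mu_\ell)$.
\item[(b)] The Kummer homomorphism of $y(1)$ modulo $\lambda$ extends to a character $d$ of $G_{H_\fp}$, unramified outside $\pi\fp$, whose corestriction to $G_K$ does not factor through $\cG_\fp$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{p:fermat} and (S2), $G_K$ permutes the $y(t)$ through its projection to $\Delta_\fp$, and $y(\zeta t)=\nu_0(\zeta)^{-1}y(t)$. By (S3), every $y(t)$ reduces to $-\beta(\Fr_\fP)$ above $\fP$, and to $+\beta(\Fr_\fP)$ above $\ov\fP$.

For (a), take $\chi'=\nu_0$ on $\mu_\ell$. The sum is $\ell R$, where $R$ is the sum of the $y(t)$ over the prime-to-$\ell$ part of $\Delta_\fp$. Suppose $R$ is torsion, and let $R'$ be a prime-to-$\ell$ multiple of $R$ of $\ell$-power order. Inertia at $\fP$ fixes $R'$ and also acts on it through $\chi'^{-1}$, so $R'\in J[\lambda]$. Since $J[\lambda]$ injects under reduction, $R'$ equals both a nonzero point of $J[\lambda]$ and its negative, which is absurd.

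For (b), $G_{H_\fp}$ acts on $y(1)$ through a character $\eta$ with values in $\mu_\ell$. Choose $z$ with $\lambda z=y(1)$, and put $d(\sigma)=\eta(\sigma)^{-1}\sigma z-z$. On inertia above $\fp$, this is $(\eta(\sigma)^{-1}-1)/\lambda$ times the reduction of $y(1)$. Take elements of the inertia groups of $G_K$ at $\fP$ and at $\ov\fP$ that map to the same generator of $\Delta_\fp$. Their transfers to $G_{H_\fp}$ are their $\#\cG_\fp$-th powers, and $\eta$ takes the same nontrivial value on these. So the corestriction of $d$ takes opposite nonzero values on the two elements.
\end{proof}

\section{Deformation and descent}

Fix $\chi_*\in\cX$. By Chebotarev's theorem, fix a prime $\fp_0\ne\fq$ as in Proposition \ref{p:split}(a) at which $\chi_*$ is unramified. Let $S$ consist of $\pi,\fq,\fp_0$ and the primes where $\chi_*$ ramifies. In this section, $\chi_0,\chi\in\cX$ are any characters unramified outside $S$.

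\subsection{A tame deformation}

Choose $g\in G_{K(\mu_{\ell^\infty})}$ with three properties: $\beta(g)\ne0$; $\psi(g)$ has infinite order; and, for a generator $x$ of each prime of $K$ above a split prime of $S$, $g$ moves some $\ell$-power root of $x/\bar x$. The first condition defines a nonempty open set, and the others remove finitely many nowhere dense subgroups. Choose split primes $\fl_i\notin S$, with $\Nm\fl_i\equiv1\pmod{\ell^{i+1}}$, whose Frobenius elements tend to $g$. Choose surjections $\kappa_i\colon\cG_{\fl_i}\to\Z/\ell^i$.

All limits below are taken along a fixed nonprincipal ultrafilter. Put
\[ \Lambda=O[[T]],\qquad\ov\Lambda=\F_\ell[[T]],\qquad\mathbf G=\textstyle\prod_iG_K,\qquad\kappa=(1+T)^{\lim\kappa_i}\colon\mathbf G\to\Lambda^\times. \]
The character $\kappa$ is trivial on decomposition groups at nonsplit primes. For a split prime $\fp=\fP\ov\fP$ in $S$, the choice of $g$ gives
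\[ o_\fp:=\ord_T(\kappa(\Fr_\fP)-1\bmod\lambda)<\infty. \]

An \emph{admissible prime} is a sequence $\fr=(\fr_i)$ of inert primes with $\Nm\fr_i\to-1$ in $\Z_\ell$, up to equality along the ultrafilter. Over $\ov\Lambda$ we admit every sequence of inert primes, including constant ones. A \emph{vertex} $\fm$ is a finite set of admissible primes. We also write $\fm$ for their product, and we usually omit the index $i$.

Every object below is first formed over the finite ring $O[\Z/\ell^i]/M$. Here $M=M_i$ is a power of $\ell$ tending to infinity, with $\ell M\mid\Nm\fr_i+1$ for the primes in use. Over $\ov\Lambda$ we take $M=\ell$ and reduce modulo $\lambda$. The Galois cohomology complexes that occur are perfect, and their minimal models have bounded size because the number of ramified primes is bounded. So these complexes, and the maps and homotopies between them, are given by matrices of bounded size. We pass to the limit entry by entry in the compact ring $\Lambda$. Exact triangles and dualities are preserved.

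\subsection{Selmer complexes}

Let $\rho_+=\psi\chi_0\chi\kappa$ and $\rho_-=\ov{\psi\chi_0}\,\chi\kappa$, where the bar conjugates the values in $O$. The induction of either character to $F$ has cyclotomic determinant, and so is symplectically self-dual.

At an admissible prime, $\rho_\pm$ is locally trivial. The local $H^1$ is a hyperbolic plane for the resulting symmetric Tate pairing. Its two isotropic lines are the unramified line and the \emph{transverse} line, which consists of the characters that kill a uniformizer of $F_\fr$.

Let $D_\pm(\fm)$ be the Selmer complex \cite{Nek1} of $\rho_\pm$ with the following local conditions:
\begin{itemize}
\item at $\lambda$, and at inert primes where $\rho_\pm$ ramifies, the Kummer image of the corresponding twist of $J$, tensored with $\Lambda$ and placed in degree $1$;
\item at $\fl$, and at the other split primes where $\rho_\pm$ ramifies, the whole local complex at one prime of $K$ and zero at its conjugate;
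\item at primes of $\fm$, the sum of $H^0$ and the transverse line;
\item elsewhere, the unramified condition.
\end{itemize}
Define $\ov D_\pm(\fm)$ over $\ov\Lambda$ by the same recipe for the character $\kappa$, using at $\lambda$ the reduction of the condition for $\rho_\pm$.

These complexes are self-dual by Poitou--Tate duality \cite[\S6.3]{Nek1}. The zero condition above $\fl$ kills $H^0$ modulo the maximal ideal. So each complex is a square matrix in degrees $1$ and $2$, and has a determinant, defined up to a unit.

A \emph{coefficient field} $\Bbbk$ is the residue field of a prime of $\Lambda$ not containing $\lambda$ in the case of $D_\pm$, and is $\F_\ell((T))$ in the case of $\ov D_\pm$. Over $\Bbbk$, the local complexes at the ramified primes other than $\lambda$ are acyclic; at $\fl$ this uses that $\psi(g)$ has infinite order. Hence $H^1$ of the Selmer complex is the subspace of the global $H^1$ cut out by the local conditions. At $T=0$, the dimensions of $H^1(D_\pm(\emptyset)\otimes K_\lambda)$ are the Selmer coranks of $J_{\chi_0\chi^{\pm1}}$.

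Evaluating cochains embeds the global $H^1$ in $H^1(\mathbf G,\Bbbk(\rho_\pm))$. Indeed, evaluation on generators of the maximal pro-$\ell$ quotient is, modulo the maximal ideal, bijective on $H^0$ and injective on $H^1$. By considering the minimal model of its cone, the same holds over $\Bbbk$.

\begin{lem}\label{l:one}
Let $D=D_\pm(\fm)$ and $D^\fr=D_\pm(\fm\sd\fr)$, where $\sd$ is symmetric difference. Let $\loc_\fr$ be the map from $H^1(D)$ to the line defining its local condition at $\fr$.
\begin{enumerate}
\item[(a)] Over $\Bbbk$, $\dim H^1(D^\fr)-\dim H^1(D)$ is $-1$ if $\loc_\fr\ne0$, and is $+1$ otherwise.
\item[(b)] Over the localization at a height one prime, with valuation $v$, suppose $H^1(D)$ is generated by an element $z$ with $\loc_\fr z\ne0$. Then
\[ v(\det D^\fr)=\len H^2(D)_{\mathrm{tors}}+2v(\loc_\fr z). \]
\end{enumerate}
The same holds for $\ov D_\pm$, with (b) taken over $\ov\Lambda$.
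\end{lem}

\begin{proof}
Let $D_0$ and $D_\infty$ be the mutually dual complexes in which the line at $\fr$ is replaced by $0$ and by the plane. By duality, the image of $H^1(D_\infty)$ in the plane over $\Bbbk$ is its own orthogonal complement. So it is one of the two lines, which gives (a).

In (b) we have $H^1(D_0)=0$ and $H^1(D_\infty)=H^1(D)$. The long exact sequences give
\[ \len H^2(D_0)_{\mathrm{tors}}=\len H^2(D)_{\mathrm{tors}}+v(\loc_\fr z),\qquad\len H^2(D^\fr)=\len H^2(D_\infty)+v(\loc_\fr z). \]
The groups $H^2(D_0)$ and $H^2(D_\infty)$ are cokernels of transposed matrices, so their torsion lengths agree.
\end{proof}

\begin{lem}\label{l:cheb}
Given at most four nonzero Selmer classes over $\Bbbk$, for characters of the form $\rho_\pm$, there is a new prime $\fr$, admissible over $\Lambda$, at which none of them vanishes. We may also require that the ring class characters of conductor $\fr$ and order dividing $M$ are locally trivial above $S$.
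\end{lem}

\begin{proof}
Let $E$ be generated over $\Kab$ by the $\ell$-power roots of the $S$-units, and put $\mathbf H=\prod_iG_E$. Let $x$ be one of the classes, with character $\rho$. There is a $\tau\in\mathbf G$ with trivial cyclotomic character and $\rho(\tau)^2\ne1$. Take it in inertia at $\lambda$ in characteristic $0$, and in inertia at $\fl$ in characteristic $\ell$.

By Sah's lemma, $x$ is nonzero on $\prod_iG_{\Kab}$. For $h$ in that group, $[\tau,h]\in\mathbf H$ and $x([\tau,h])=(\rho(\tau)-1)x(h)$. So $x$ is nonzero on $\mathbf H$.

Let $\iota$ be complex conjugation. The homomorphism $h\mapsto x((\iota h)^2)=x(\iota h\iota)+x(h)$ on $\mathbf H$ is nonzero, since its two terms have different $\tau$-eigenvalues. Its kernel has index at least $5$, so four such kernels cannot cover $\mathbf H$. Choose $h=(h_i)$ outside them. Then choose $\fr_i$ with Frobenius $\iota h_i$ in a sufficiently large finite quotient of $G_F$.
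\end{proof}

Thus adjoining a prime can replace up to four nonzero dimensions $d$ by $d-1$ at once, while each dimension $0$ becomes $1$. In particular, $D_+(\fm)\otimes\Bbbk$ is acyclic for some $\fm$, and then so is $D_+(\fm)\otimes\Frac\Lambda$; likewise for $D_-$. By Lemma \ref{l:one}(a), the parity of $\dim H^1(D_\pm(\fm)\otimes\Bbbk)$ is therefore independent of $\Bbbk$ at every vertex.

\subsection{Rigidity}

Fix signs $s(\fm)=s(\emptyset)(-1)^{\#\fm}$, and put $D(\fm)=D_{s(\fm)}(\fm)$ and $D'(\fm)=D_{-s(\fm)}(\fm)$. A \emph{Kolyvagin system} over $\Bbbk$ is a family of classes $c_\fm\in H^1(D(\fm)\otimes\Bbbk)$ such that $\loc_\fr c_\fm$ and $\loc_\fr c_{\fm\sd\fr}$ agree up to a unit of $\Lambda$. A vertex is \emph{core} if, over $\Bbbk$, $D'(\fm)$ is acyclic and $\dim H^1(D(\fm))=1$. For adjacent core vertices $\fm$ and $\fm\sd\fr$, put
\begin{equation}\label{e:theta}
\theta(\fm,\fr)=\frac{(\loc_\fr c_\fm)^2}{\det D'(\fm)\,\det D'(\fm\sd\fr)}.
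\end{equation}
Up to a unit, this is symmetric in the two vertices. We make the same definitions for $\ov D$.

\begin{prop}\label{p:rigid}
Let $c$ be a nonzero Kolyvagin system. Then $c_\fm\ne0$ if and only if $\fm$ is core. If $\Bbbk=\Frac\Lambda$ or $\F_\ell((T))$, then the valuation of $\theta(\fm,\fr)$ at any height one prime of $\Lambda$, respectively $\ov\Lambda$, is independent of $(\fm,\fr)$.
\end{prop}

\begin{proof}
Suppose $c_\fm\ne0$. If $H^1(D'(\fm))$ has a nonzero class, choose $\fr$ at which neither this class nor $c_\fm$ vanishes. By Lemma \ref{l:one}(a), $\loc_\fr$ is then zero on $H^1(D(\fm\fr))$, although it is nonzero on $c_{\fm\fr}$. So $D'(\fm)$ is acyclic. Applying this at a vertex $\fm\fr$ with $\loc_\fr c_\fm\ne0$ shows that $\dim H^1(D(\fm))=1$. So $\fm$ is core.

Next, any two core vertices $\fm$ and $\fm'$ are joined by a path of core vertices. To see this, take $\fs\in\fm\sd\fm'$. By Lemma \ref{l:cheb}, we can adjoin new primes one at a time, keeping $\fm$ and $\fm'$ core, until $\fm\sd\fs$ also becomes core. Now induct on $\#(\fm\sd\fm')$.

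Along such a path the maps $\loc_\fr$ are injective, so $c$ is nonzero at every core vertex. Finally, Lemma \ref{l:one}(b) shows that for fixed $\fm$ the valuation of $\theta(\fm,\fr)$ does not depend on $\fr$.
\end{proof}

\subsection{Derivative classes}

Let $A=J_{\chi_0}$, and let $\fa$ be an ideal supported on $S$. Suppose we are given points $y_\fm(t)\in A(\Kab)$, for $t$ in the group \eqref{e:cft}. We let $\Z_K$ act on them in the usual or the conjugate way, according to the sign $s(\fm)$. Assume:
\begin{enumerate}
\item[(E1)] $\sigma y_\fm(t)=y_\fm(\sigma t)$, and $\chi(t)y_\fm(t)$ depends only on the image of $t$ in $\cG_{\fa\fl\fm}$;
\item[(E2)] $\sum_{t'\in\Delta_\fr}y_\fm(tt')=0$ for $\fr\in\fm$;
\item[(E3)] $y_\fm(t)\equiv\Fr y_{\fm\smallsetminus\fr}(t)$ modulo a prime above $\fr\in\fm$, where $\Fr\in G_F$ is a Frobenius element.
\end{enumerate}
By \S\ref{s:hecke} and (S3), these hold for the images of the CM points $Q_{\fl\fm}(t)$, translated by any fixed element supported on $S$. Here we may use a suitable multiple of any parametrization of $A$ over $F$ that kills the Hodge class and has maximal level outside $S$.

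Choose surjections $\log_\fr\colon\Delta_\fr\to\Z/M$; they factor through $\cG_\fr$. Put
\begin{equation}\label{e:deriv}
R_\fm=\sum_{t\in\cG_{\fa\fl\fm}}\chi(t)\kappa(t)\prod_{\fr\in\fm}\log_\fr(t)\;y_\fm(t).
\end{equation}

\begin{prop}\label{p:koly}
The Kummer homomorphisms of the $R_\fm$ are the restrictions of a Kolyvagin system over $\Frac\Lambda$, which is given by $\Lambda$-valued cocycles. We also get a Kolyvagin system in each of the following variants:
\begin{enumerate}
\item[(i)] over $K_\lambda$, if $\fl$ and $\kappa$ are omitted and $\pi\mid\fa$;
\item[(ii)] over $\F_\ell((T))$, if $\fa=\fp_0$, the characters $\chi_0,\chi$ are unramified at inert primes, $M=\ell$, and $\log_\fr$ is extended to a character of $\cG_{\fp_0\fr}$.
\end{enumerate}
\end{prop}

\begin{proof}
Twist the Galois action by $\chi\kappa$. Let $y$ be the sum of the $\chi(t)\kappa(t)y_\fm(t)$ over the common kernel of the $\log_\fr$. Then $G_K$ acts on $y$ through $(\Z/M)^\fm$, with generators $\sigma_\fr$. We have $R_\fm=\partial y$, where $\partial=\prod_\fr\partial_\fr$ and $\partial_\fr=\sum_{k<M}k\sigma_\fr^k$.

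By (E2), the norm of each cyclic factor kills $y$. The group ring modulo these norms is torsion-free, and in it $(\sigma_\fr-1)\partial_\fr=M$. So we may form Kolyvagin's cocycle
\[ c_\fm(\sigma)=(\sigma-1)\frac{R_\fm}M-\frac{(\sigma-1)\partial}M\,y. \]
It is unramified outside $S$, $\fl$ and $\fm$. The decomposition group at $\lambda$ fixes $y$, so there $c_\fm$ is a Kummer class. At $\fl$ and at the primes of $S\smallsetminus\pi$, the local cohomology vanishes over $\Frac\Lambda$ and over $K_\lambda$. In (ii) it vanishes at the split ones, and the inert ones are primes of good reduction.

Let $\fr\in\fm$ and $m=(\Nm\fr+1)/M$, and let $R'$ be the reduction of $R_{\fm\smallsetminus\fr}$ at $\fr$. Let $\varphi$ be a Frobenius element of $K_\fr$ that fixes all ring class fields. It acts on the reduction of $A$ as $-\Nm\fr$, so $c_{\fm\smallsetminus\fr}(\varphi)=-mR'$. By (E3), $\prod_{\fs\ne\fr}\partial_\fs y$ reduces to $m\Fr R'$, so $c_\fm(\sigma_\fr)=-m\Fr R'$. It also follows that $R_\fm$ reduces to a multiple of $Mm\Fr R'=0$, whence $c_\fm(\varphi)=0$. Since $\Fr$ interchanges the two actions of $\Z_K$, this proves the transverse condition and the Kolyvagin relation.
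\end{proof}

\section{Nontorsion}

\subsection{Reduction modulo $\lambda$}

Take $\chi_0,\chi,\phi$ from Proposition \ref{p:aux}. Let $\fa$ be the product of the primes outside $\pi\fq$ at which $\chi$ ramifies, times $\fq$ if both $\chi_0\chi^{\pm1}$ ramify at $\fq$. In that last case, $g_\fq$ represents an edge of the tree that leaves the apartment of $K_\fq^\times$.

Put $y_\fm(t)=\phi(Q_{\fa\fl\fm}(t))$, and let $s(\fm)=+$ exactly when these CM points lie on $Y'$. Then (E1)--(E3) hold after multiplication by a fixed integer; for (E1) this uses Proposition \ref{p:aux}(b). Dividing by that integer again, we get a Kolyvagin system $c$ over $\Frac\Lambda$ with $\loc_\fr c_\fm\in\Lambda[1/\ell]$. Variant (i), with $\pi\fa$ for $\fa$, gives a system $c^0$ over $K_\lambda$.

\begin{prop}\label{p:nonzero}
The system $c^0$ is nonzero.
\end{prop}

\begin{proof}
Classes over $\Frac\Lambda$ or $\F_\ell((T))$, and their localizations, can be read off from Kummer homomorphisms. Indeed, $x([\tau,\varphi])=Tx(\varphi)$ if $\rho(\tau)=1+T$ and $\rho(\varphi)=1$.

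\emph{Step 1: a system modulo $\lambda$.} Modulo $\lambda$, the Kummer homomorphism of $\phi(Q)$ depends only on $Q$ modulo $P_1\times I$. For a vertex $\fm$ over $\ov\Lambda$, let $b_\fm$ be the Kummer homomorphism modulo $\lambda$ of \eqref{e:deriv}, formed with $\fa=1$ and without the factor $\chi$. To define the weights $\log_\fr$ here, choose representatives for the cosets of $\prod_{\fr\in\fm}\Delta_\fr$. By \eqref{e:norm}, the choice is irrelevant.

By \eqref{e:norm} again, adding a split prime $\fp\in S\smallsetminus\fq$ to the conductor multiplies $b$ by
\[ a_\fp-\kappa(\Fr_\fP)-\kappa(\Fr_\fP)^{-1}, \]
where $a_\fp$ is the Hecke eigenvalue. This factor has $T$-order at most $2o_\fp$. The map $\phi$ is also an eigenvector of the Iwahori--Hecke operator of $\varpi$. That operator sends an edge of the apartment to the next edge plus a $\Delta_\fq$-orbit. So adding $\fq$ multiplies $b$, up to a unit, by $a_\fq-\kappa(\Fr_\fQ)^{-1}$ for some $a_\fq\in\F_\ell$, which has order at most $o_\fq$.

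Apply variant (ii) to the points $\phi(Q_{\fp_0\fl\fm}(\tau t))-\phi(Q_{\fp_0\fl\fm}(t))$, where $\tau\in\Delta_\fl$ has $\kappa(\tau)=1+T$. In place of $\chi$, use the character unramified outside $\pi\fq\fp_0$ that equals $\nu^{-1}$ on $N_1\times\Z_{K,\fq}^\times$. It exists because $\mu_\ell$ is a direct factor of $\Delta_{\fp_0}$, and it agrees with $\chi$ on $K_\lambda^\times$. These points are images of divisors of degree zero, so (E1)--(E3) hold exactly. The resulting system is a nonzero scalar multiple of $b$. Hence $b$ is a Kolyvagin system for $\ov D$.

\emph{Step 2: the class $b_\emptyset$.} Apply Shapiro's lemma to the characters $d$ of Proposition \ref{p:split}(b) for $\fp=\fl_i$. In the limit we get a global class $\mathbf d$ with coefficients in $\ov\Lambda(\kappa)$, whose value at $T=0$ is the corestriction. The torsion of this $H^1$ is generated by $(\kappa-1)/T$, whose value at $T=0$ factors through $\cG_\fl$. So $\mathbf d$ is not divisible by $T$ modulo torsion.

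The construction of $b_\emptyset$ applies to any equivariant map on $Y'$. Two $\F_\ell$-torsors with the same geometric class differ by a constant character, and $\sum_t\kappa(t)$ tends to $0$. So the result depends only on the class of the map in $\Omega$, and does so linearly. It is also $\delta$-invariant, because $\delta$ moves the CM points by an element of $\ker\kappa$.

On the map $\Phi$ of \eqref{e:old}, the result is $(\kappa(\Fr_\fQ)^{-1}-1)\mathbf d\ne0$. By Lemma \ref{l:omega} and Proposition \ref{p:aux}(c), $b_\emptyset$ is therefore an $\F_\ell^\times$-multiple of this class. In particular $\emptyset$ is core for $b$. A generator of $H^1(\ov D(\emptyset))$ is a $\ov\Lambda$-multiple of $\mathbf d$ modulo torsion. Lemma \ref{l:one}(b) and Proposition \ref{p:rigid} now give
\begin{equation}\label{e:base}
\ord_T\theta_b\le2o_\fq
\end{equation}
for every pair of adjacent core vertices, where $\theta_b$ is the quotient \eqref{e:theta} for $b$.

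\emph{Step 3: comparison with $c$.} Let $\fn$ be the set of inert primes dividing $\fa$. By \eqref{e:norm}, for each $\fp\in\fn$ we may replace the weight $\chi$ on $\Delta_\fp$ by $\chi-1$. Modulo $\lambda$, the function $(\chi-1)/\lambda$ is a nonzero multiple of $\log_\fp$. Replace $c$ by $\lambda^{-\#\fn}c$. By Step 1, the Kummer homomorphism of $c_\fm$ is then integral and reduces to $\mathcal E\,b_{\fn\fm}$, where
\[ 2\ord_T\mathcal E\le-2o_\fq+2\sum_{\fp\in S\text{ split}}e_\fp o_\fp. \]
Here $e_\fp$ is the number of the characters $\rho_\pm$ that ramify at $\fp$.

Now compare $D_\pm(\fm)\otimes\ov\Lambda$ with $\ov D_\pm(\fn\fm)$. At $\fp\in\fn$, the Kummer image reduces to $H^0$ together with the line spanned by $\chi$, which is transverse. So the two complexes differ only at the split primes of $S$ where $\rho_\pm$ ramifies. At each of the two primes of $K$ above such a $\fp$, the unramified complex and the quotient by it have cohomology of length $o_\fp$, in degrees $1$ and $2$ respectively. Enlarging the condition at one prime and shrinking it at the other thus raises the order of the determinant by $2o_\fp$.

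By Lemma \ref{l:cheb}, choose $\fm$ and $\fr$, admissible over $\Lambda$, such that $\fn\fm$ and $\fn\fm\fr$ are core for $b$. Then $\fm$ and $\fm\fr$ are core for $c$, and $\theta=\theta(\fm,\fr)$ is a unit at the prime $(\lambda)$. In particular $c\ne0$. Combining the preceding two paragraphs with \eqref{e:base}, we obtain
\begin{equation}\label{e:upper}
\ord_T(\theta\bmod\lambda)\le0.
\end{equation}

\emph{Step 4: $\theta$ is a unit.} Let $\wp\ne(\lambda)$ be a height one prime of $\Lambda$. By Lemma \ref{l:cheb} and the parity statement following it, there are adjacent vertices that are core over the residue field of $\wp$. For these, the denominator of \eqref{e:theta} is a unit at $\wp$ and the numerator is integral at $\wp$. By Proposition \ref{p:rigid}, $\theta$ is integral at $\wp$. Hence $\theta\in\Lambda$, and \eqref{e:upper} gives $\theta\in\Lambda^\times$.

Taking $\wp=(T)$, we find a localization $\loc_\fr c_\fm$ that is nonzero at $T=0$. By \eqref{e:norm} for the prime $\fl$, its value there is a multiple of $\loc_\fr c^0_\fm$.
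\end{proof}

\subsection{Changing the complementary twist}

Let $\{\chi_1,\chi_2\}=\{\chi_0\chi^{\pm1}\}$, ordered so that $D(\emptyset)$ belongs to $\chi_1$. After conjugating coefficients, we may assume $s(\emptyset)=+$. Let $\chi_3=\chi'$ and $\chi_4=\chi'^{-1}$, where $\chi'$ comes from Proposition \ref{p:split}(a) for $\fp_0$.

For $j\in\{1,3\}$ and $k\in\{2,4\}$, the pair $(j,k)$ will refer to the setting of \S4, with the square roots in $\cX$ of $\chi_j\chi_k$ and $\chi_j/\chi_k$ in place of $\chi_0$ and $\chi$. We work over $K_\lambda$, without $\fl$. The pairs $(1,2)$ and $(3,4)$ carry nonzero Kolyvagin systems, and the second system is nonzero at $\emptyset$. By Proposition \ref{p:rigid}, the Selmer coranks $r_j$ of the $J_{\chi_j}$ satisfy
\[ r_1\text{ odd},\qquad r_2\text{ even},\qquad r_3=1,\qquad r_4=0. \]

Let $\xi$ be a ring class character of $\ell$-power order that is locally trivial above $S$, and whose conductor $\fm$ is a product of an even number of inert primes. Each of these primes contributes $-1$ to the root number, so $\psi\chi_j\xi$ and $\psi\chi_j$ have the same sign. Let $R_{jk}(\xi)=\sum_t\chi(t)\xi(t)y_\fm(t)$ be the weighted trace for the pair $(j,k)$. It lies in the eigenspace of $J(\Kab)\otimes_{\Z_K}K(\xi)$ that corresponds to $\psi\chi_j\xi$. We quote two results.
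\begin{enumerate}
\item[(GZ)] The Gross--Zagier formula \cite[Theorems 1.2 and 1.3]{YZZ}. The weighted trace in $A(\Kab)\otimes_{\Z_F}\C$ has two components, one for each action of $\Z_K$, and the first is $R_{jk}(\xi)$. Its height is
\[ C_{jk}\,C(\xi)\,\frac d{ds}\Bigl(L(\psi\chi_j\xi,s)L(\ov{\psi\chi_k}\xi,s)\Bigr)\Big|_{s=1}. \]
The constant $C_{jk}$ is independent of $\xi$, since $\xi$ is locally trivial above $S$. The factor $C(\xi)$ is independent of $(j,k)$, since the local data at $\fm$ are the same for all four pairs. If $\psi\chi_j$ and $\psi\chi_k$ have opposite signs, then $C_{jk}\ne0$ for some parametrization by a Shimura curve with maximal level outside $S$.
\item[(K)] If $\xi\ne1$ and one of these $L$-functions vanishes to order $r\le1$, then the corresponding eigenspace has dimension $r$. This is the Gross--Zagier--Kolyvagin theorem for Hilbert newforms of weight two with trivial central character and a supercuspidal component. It follows from \cite{YZZ} and \cite[Theorem 3.2]{Nek2}, applied with an auxiliary CM extension other than $K$ that is supplied by \cite{FH}.
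\end{enumerate}

\begin{prop}\label{p:swap}
The signs of $\psi\chi_1,\psi\chi_2,\psi\chi_3,\psi\chi_4$ are $-1,+1,-1,+1$, and the pairs $(1,4)$ and $(3,2)$ also carry nonzero Kolyvagin systems of CM points.
\end{prop}

\begin{proof}
Using Lemma \ref{l:cheb}, including its last requirement, choose $\fm\ne\emptyset$ of even size and $\fr$ such that $\fm$ and $\fm\fr$ are core for all four pairs. For a parametrized pair $(j,k)$, reduce
\[ \sum_t\chi(t)\prod_{\fs\in\fm}\frac{(1+X_\fs)^{\log_\fs(t)}-1}{X_\fs}\;y_\fm(t) \]
at $\fr$. All our twists of $J$ are isomorphic over $K_\fr$, and their group of points over the residue field, taken modulo $M$, is $O/M$. In the limit we get a power series $h_{jk}\in O[[X_\fs:\fs\in\fm]]$.

By the proof of Proposition \ref{p:koly}, $h_{jk}(0)$ is $\loc_\fr c_\fm$ up to a unit. So $h=h_{12}h_{34}$ has $h(0)\ne0$. A tuple of nontrivial $\ell$-power roots of unity $1+X_\fs$ defines a character $\xi$ for almost all $i$. By (E2), $h_{jk}\prod_\fs X_\fs$ at this tuple is the limit of the reductions of $R_{jk}(\xi)$. These tuples are Zariski dense.

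Take such a tuple with $h\ne0$. Torsion over ring class fields is bounded, so $R_{12}(\xi)$ and $R_{34}(\xi)$ are nontorsion for almost all $i$. By (GZ) and (K), the four twisted $L$-functions vanish to orders $1,0,1,0$. This gives the signs.

Now fix parametrizations with $C_{14}C_{32}\ne0$, and put $h'=h_{14}h_{32}$. For any tuple with $h\ne0$, (GZ) and (K) show that $R_{14}(\xi)$ is a nonzero multiple of $R_{12}(\xi)$, and that $R_{32}(\xi)$ is a nonzero multiple of $R_{34}(\xi)$. They also show that all second components vanish. The $L$-values cancel in the ratio of heights, so
\[ R_{12}(\xi)\otimes R_{34}(\xi)=\gamma\,R_{14}(\xi)\otimes R_{32}(\xi),\qquad\gamma\in K(\xi),\quad\gamma\bar\gamma=C:=\frac{C_{12}C_{34}}{C_{14}C_{32}}. \]
The field $K(\xi)$ has only one prime above $\ell$, so the valuation of $\gamma$ there is independent of $i$. We may therefore clear denominators and torsion by a fixed power of $\ell$, reduce at $\fr$, and pass to the limit.

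This gives $hh^*=C\,h'h'^*$ at the tuple, where $*$ conjugates $O$ and inverts each $1+X_\fs$. By density, it is an identity of power series. Setting all $X_\fs=0$ gives $h_{14}(0)h_{32}(0)\ne0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $J_n=J_{\chi_*}$ over $F$. By Proposition \ref{p:aux}(a), $\chi_*$ is $\chi_1$ if $r$ is odd and $\chi_2$ if $r$ is even. Proposition \ref{p:swap} gives the sign.

If $r=1$, then $\emptyset$ is core for the pair $(1,4)$. By Propositions \ref{p:swap} and \ref{p:rigid}, $R_{14}(1)$ is a nontorsion point of $J_n(K)$, so the rank is $1$. By (GZ), $L(\psi\chi_1,s)L(\ov{\psi\chi_4},s)$ has a simple zero. The signs place this zero in the first factor.

If $r=0$, then the rank is $0$. The same argument for the pair $(3,2)$ gives $L(\psi\chi_2,1)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:syl} for $\ell=5,7$]
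By Proposition \ref{p:descent} below, $r\le2$. By Theorem \ref{t:main}, $r$ is odd. So $r=1$, and the same theorem gives the rank.
\end{proof}

\appendix
\section{A first descent}
\numberwithin{equation}{section}

The following bound is a weak form of the descents in \cite{Fad,Shu}.

\begin{prop}\label{p:descent}
Let $\ell\in\{5,7\}$ and $\ell\nmid n$. If $n$ has $m$ distinct prime factors in $K$, then $r\le m$.
\end{prop}

\begin{proof}
On the model $y^\ell=n^{a+b}x^a(1-x)^b$, the Kummer map of $\lambda$ is evaluation of $x$ on divisors, with values in $K^\times/K^{\times\ell}$ \cite{Fad,Shu}. The equation shows that Selmer classes have valuation divisible by $\ell$ at every prime not dividing $n$. Put $g=(\ell-1)/2$. We claim that locally at $\lambda$ they lie in $(1+\lambda^gO)K_\lambda^{\times\ell}$.

Let $(x,y)$ be a point with $x\ne0,1$ over a finite extension of $K_\lambda$. Identify the integers of this field modulo $\ell$ with $\F[t]/(t^e)$, and let $\partial=t\,d/dt$. The kernel of $\partial$ consists of the $\ell$th powers. Permuting $0,1,\infty$ preserves the group generated by $x$, $n$ and the $\ell$th powers, so we may assume that $x$ is a unit. It is then enough to show that $\lambda^g\mid\partial x$, and to take norms.

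Write $1-x=t^{\ell k}w$ with $w$ a unit. Then $a\,\partial x/x+b\,\partial w/w=0$. If $k>0$, this forces $\partial w=\partial x=0$. If $k=0$, it says that $z\,\partial z=0$ for $z=x-a/(a+b)$. The valuation of $\partial z$ is at least that of $z$, and $(\ell)=(\lambda^{2g})$, so the claim follows.

Since $\ell$ is regular, $\Z_K^\times/\Z_K^{\times\ell}$ injects into $K_\lambda^\times/K_\lambda^{\times\ell}$. Its $\operatorname{Gal}(K/\Q)$-eigenvectors have exact levels $1,2$ if $\ell=5$, and $1,2,4$ if $\ell=7$, in the filtration by the groups $1+\lambda^iO$. So the units contribute at most one dimension, and the $\lambda$-Selmer group has dimension at most $m+1$. The nonzero $\lambda$-power torsion of $J_n(K)$ accounts for one dimension.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} A.~Burungale and Y.~Tian, \emph{A proof of Sylvester's conjecture}, arXiv:2609.14893.

\bibitem{BH} C.~Bushnell and G.~Henniart, \emph{The local Langlands conjecture for $\mathrm{GL}(2)$}, Springer, 2006.

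\bibitem{Car} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math.\ \textbf{59} (1986).

\bibitem{DV} S.~Dasgupta and J.~Voight, \emph{Sylvester's problem and mock Heegner points}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{146} (2018); arXiv:1707.05874.

\bibitem{DT} A.~Diaconu and Y.~Tian, \emph{Twisted Fermat curves over totally real fields}, Ann.\ of Math.\ \textbf{162} (2005).

\bibitem{Fad} D.~K.~Faddeev, \emph{Invariants of divisor classes for the curves $x^k(1-x)=y^l$ in an $l$-adic cyclotomic field}, Trudy Mat.\ Inst.\ Steklov.\ \textbf{64} (1961).

\bibitem{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann.\ of Math.\ \textbf{142} (1995).

\bibitem{GV} R.~Greenberg and V.~Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent.\ Math.\ \textbf{142} (2000).

\bibitem{GR} B.~Gross and D.~Rohrlich, \emph{Some results on the Mordell--Weil group of the Jacobian of the Fermat curve}, Invent.\ Math.\ \textbf{44} (1978).

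\bibitem{How} B.~Howard, \emph{Bipartite Euler systems}, J.\ Reine Angew.\ Math.\ \textbf{597} (2006).

\bibitem{KN} D.~Kriz and A.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.

\bibitem{MR} B.~Mazur and K.~Rubin, \emph{Kolyvagin systems}, Mem.\ Amer.\ Math.\ Soc.\ \textbf{168} (2004).

\bibitem{Nek1} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem{Nek2} J.~Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in $L$-functions and Galois representations, Cambridge Univ.\ Press, 2007.

\bibitem{OA} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, 2026.

\bibitem{Shi} G.~Shimura, \emph{Construction of class fields and zeta functions of algebraic curves}, Ann.\ of Math.\ \textbf{85} (1967).

\bibitem{Shu} J.~Shu, \emph{Root numbers and Selmer groups for the Jacobian varieties of Fermat curves}, arXiv:1809.09285.

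\bibitem{Sw} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, preprint, 2020.

\bibitem{Tak} K.~Takeuchi, \emph{Commensurability classes of arithmetic triangle groups}, J.\ Fac.\ Sci.\ Univ.\ Tokyo \textbf{24} (1977).

\bibitem{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Princeton Univ.\ Press, 2013.

\end{thebibliography}
\end{document}
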